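# Right-angled pentagons and the identification of PGL₂ and G₂ among groups of finite Morley rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterise $\mathrm{PGL}_2$ and $G_2$ among groups of finite Morley rank by the centraliser of an involution, with no inductive hypothesis. The first characterisation proves the $A_1$-conjecture of Deloro and Wiscons and eliminates the configuration CiBo₂. The second eliminates the characteristic 3 configuration left open by Burdges and Cherlin. Together with their work, it shows that every simple $K^*$-group of odd type and 2-rank at least 3 is algebraic.

## 1. Introduction

The Cherlin–Zilber conjecture asserts that infinite simple groups of finite Morley rank are algebraic. A counterexample with involutions must have odd type [ABC, BBC]. A minimal counterexample is a $K^*$-group, meaning that its proper infinite definable simple sections are algebraic. The best previous results in odd type are the following.

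* Burdges [Bu], using [BBN, BCJ], proved that simple $K^*$-groups of Prüfer 2-rank at least 3 are algebraic. Borovik and Burdges [BB] extended this to normal 2-rank at least 3. This leaves the identification of $\mathrm{PSL}_2$, $\mathrm{PSL}_3$, $\mathrm{PSp}_4$ and $G_2$.
* Burdges and Cherlin [BC2] studied Prüfer 2-rank 2 and 2-rank at least 3; see the survey [Ch]. They identified $\mathrm{PSp}_4$, and they identified $G_2$ except for one configuration in characteristic 3. The finite analogue of that configuration is eliminated by character theory (cf. [FW]), which is unavailable here.
* Work starting with Cherlin and Jaligot [CJ] and completed by Deloro and Jaligot [DJ] reduces the non-algebraic minimal connected simple groups of odd type to three configurations, CiBo₁, CiBo₂ and CiBo₃. None had been eliminated. Deloro and Wiscons [DW] posed the $A_1$-conjecture as a route to CiBo₂; see also [ACD].

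We prove two identification theorems.

**Theorem A.** *Let $G$ be a connected group of finite Morley rank with an involution $i$ such that $C_G(i)=A\rtimes\langle w\rangle$, where $A$ is definable and connected, $w$ is an involution inverting $A$, and $i$ is the unique involution of $A$. Then $G$ has a definable normal subgroup $N$ without involutions such that $G/N\cong \mathrm{PGL}_2(K)$, with $K$ algebraically closed of characteristic $\ne2$.*

**Theorem B.** *Let $G$ be a connected group of finite Morley rank with one conjugacy class of involutions. Suppose that for an involution $i$,*
$$C_G^\circ(i)=(L*S)\times O,$$
*where the factors are definable, $L\cong\mathrm{SL}_2(k)$ and $S\cong\mathrm{SL}_2(k')$ for algebraically closed fields $k,k'$, $L\cap S=\langle i\rangle$, and $O$ has no involutions. Then $k\cong k'$ and $G\cong G_2(k)\times O$.*

**Corollary 1** (the $A_1$-conjecture). *Let $G$ be a connected group of finite Morley rank with no infinite elementary abelian 2-subgroup. Let $C<G$ be a definable connected subgroup of finite even index in its normaliser, whose distinct conjugates intersect trivially. Then $G\cong\mathrm{PGL}_2(K)$.*

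**Corollary 2.** *The configuration CiBo₂ does not exist. Hence a minimal connected simple group of odd type is either $\mathrm{PSL}_2(K)$ or has divisible abelian Sylow 2-subgroups.*

**Corollary 3.** *Every simple $K^*$-group of finite Morley rank, of odd type and 2-rank at least 3, is algebraic.*

Corollary 3 uses the reduction in the preprints [BC2]. Nothing else here depends on them. We do not settle CiBo₁, CiBo₃, or the general case of 2-rank at most 2.

Both proofs use 5-cycles in the commuting graph of involutions. In $\mathrm{SO}_3$ these are the right-angled pentagons of Napier and Gauss. For Theorem A we derive Napier's rules from the group law and build a field from them. For Theorem B we bend one exceptional pentagon to match the two fields, and then prove a 2-local presentation of $G_2$.

## 2. Conventions and standard facts

We work in a sufficiently saturated model. Our conclusions are witnessed by definable maps, so they descend to the original model. Genericity and independence are over a small base model unless stated otherwise. We write $d(x)$ for the definable hull of $x$. We use the basic theory in [BN], including torsion lifting and Zilber's field theorem, and the following facts.

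**(F1)** Two involutions $p,q$ invert $d(pq)$, so they centralise its involutions. If there are none, then $pq$ has a unique square root $x$ in $d(pq)$, and both $x$ and the involution $px$ conjugate $p$ to $q$.

**(F2)** If $a$ is generic in a connected abelian group containing an involution $p$, then $d(a)$ contains an involution. Otherwise $a\in d(a^2)$, so $p\in d(ap)$, although $a$ and $ap$ have the same type.

**(F3)** (Hrushovski's group chunk theorem [Po1, Ch. 5].) Let a definable operation be given on independent realisations of a stationary type. Suppose that it is associative on independent triples, that $xy$ realises the type, and that any two of $x,y,xy$ are independent and define the third. Then the type is definably identified with the generic type of a connected definable group with this product. Also, a definable generic homomorphism between connected groups extends to a definable homomorphism.

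**(F4)** [Zi] If $x,y,xy$ are pairwise independent elements of a definable abelian group, then $x$ is generic in a coset of a connected subgroup, with coset and subgroup defined over the base.

**(F5)** In a connected group, centralisers of 2-tori are connected [AB]. If the group has odd type, every 2-element lies in a 2-torus, and a 2-element centralising a maximal 2-torus belongs to it [BC1].

**(F6)** Let $k$ be a field of finite Morley rank. A definable Zariski dense subgroup of $\mathrm{PSL}_2(k)$ is the whole group [Po2, MP]. In positive characteristic, infinite simple definable subgroups of $\mathrm{GL}_n(k)$ are isomorphic to algebraic groups [Po2]. In characteristic 0, $k^+$ has no proper nontrivial definable subgroup [Po1].

## 3. Proof of Theorem A

### 3.1. Generic pentagons

The group $A$ is abelian and 2-divisible, so $i$ lies in a Prüfer 2-subgroup of $A$. The connected component of a Sylow 2-subgroup containing this Prüfer group centralises it, and therefore equals it. By (F5), the involutions of $G$ form a single class $I$.

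For $p,q\in I$ put $A_p=C^\circ(p)$, and write $p\perp q$ if $p,q$ are distinct and commute. Then $p^\perp=C(p)\setminus A_p$, and $A_p$ is transitive on this set. So $G$ is transitive on *frames*, the ordered triples of involutions of a four-group. Put $\ell=\operatorname{rk}A$. An *$m$-path* is a sequence $p_0\perp\dots\perp p_m$. The set of $m$-paths has degree 1 and rank $\operatorname{rk}I+m\ell$.

Call $g$ *regular* if it is conjugate to a generic element $a$ of $A$. By (F2), $d(g)$ then contains a unique involution $p$, the *axis* of $g$, and $A_p$ is the only conjugate of $A$ containing $g$. An involution inverts $g$ exactly when it is orthogonal to the axis. The set $[g]=\{a,a^{-1}\}$ is well defined, and is a generic element of $A$ modulo inversion. Put $\overline{[a]}=[ai]$.

The first lemma follows the argument of [DW, Proposition 1], which uses an idea from [BBC].

**Lemma 3.1.** *The ends $p,q$ of a generic 2-path form a generic pair in $I^2$. Its middle term is the unique involution $p\times q$ orthogonal to both. Moreover $\operatorname{rk}I=2\ell$ and $\operatorname{rk}G=3\ell$.*

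*Proof.* For a generic 2-path $(p,r,q)$, the product $pq$ is regular with axis $r$. This gives uniqueness and the inequality $\operatorname{rk}I+2\ell\le2\operatorname{rk}I$.

Conversely, let $g$ be generic over $p$ and put $q=p^g$. Suppose $d(pq)$ has no involution, and take $x$ as in (F1). Then $gx^{-1}\in C(p)$. Replacing $g$ by $cg$, for $c\in p^\perp$ independent of $g$, preserves $x$ and the type of $g$ over $p$. But it moves $gx^{-1}$ to the other coset of $A_p$, which is impossible.

So some involution $r$ commutes with $p$ and $q$. These two do not commute. Otherwise $p^\perp$ and $q^\perp$ would be generic in $I$, while their intersection is $\{pq\}$. Thus $(p,r,q)$ is a 2-path, which gives the reverse inequality. ∎

A *generic pentagon* is a sequence $(p_j)_{j\in\mathbb Z/5}$ in which any four consecutive terms form a generic 3-path.

**Lemma 3.2.** *Let $(p_0,p_1)$ be a generic 1-path and let $p_3\in I$ be generic over it. Setting $p_2=p_1\times p_3$ and $p_4=p_3\times p_0$ gives a generic pentagon. Every generic 3-path $(p_0,\dots,p_3)$ arises in this way.*

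*Proof.* Both $(p_0,p_1,p_2,p_3)$ and $(p_3,p_4,p_0,p_1)$ have rank $5\ell$, so they are generic 3-paths. There is only one type of generic 3-path. This proves the last assertion. It also shows that the type of the pentagon is invariant under rotation by three places, hence under all rotations. ∎

### 3.2. Multiplication

Let $(e_1,e_2,e_3)$ be a frame, and let $u\in A_{e_1}$ and $v\in A_{e_2}$ be regular with $[u],[v]$ independent. The path $(ue_3,e_1,e_2,e_3v)$ is conjugate to a generic 3-path. So $uv$ is regular, by the two lemmas. Define
$$[u][v]=[uv].\tag{1}$$
This is well defined, because frames are conjugate and $e_2,e_1$ invert $u,v$ separately. It is definable, and it is commutative because $uv$ and $vu$ are conjugate.

**Lemma 3.3.** *The operation (1) is the generic multiplication of a connected definable abelian group $M$.*

*Proof.* Let $\xi,\eta,\zeta$ be independent generic classes. Choose $p\perp r$, and elements $u\in A_p$, $v\in A_r$ of classes $\xi,\eta$. Put $q=v^{-1}pr\in r^\perp$, and choose $z\in A_q$ of class $\zeta$. Then
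$$uvq=u\,pr\in p^\perp,\qquad pvz=qr\,z\in q^\perp .$$
Both are involutions, so $q$ inverts $uv$ and $p$ inverts $vz$. Hence (1) applies to $(uv,z)$ and to $(u,vz)$, and
$$(\xi\eta)\zeta=[uvz]=\xi(\eta\zeta).$$

A product of $\ell+1$ independent generic classes has rank $\ell$. By additivity of rank it is independent of one of its factors. The product of the other factors is generic, so $\xi\eta$ is independent of $\xi$, and by symmetry of $\eta$.

Thus $\eta\mapsto\xi\eta$ is onto and $n$-to-one on generic elements, for some finite $n$. Associativity gives $n^2=n$, so $n=1$. Now apply (F3). ∎

Label the vertex $p_j$ of a generic pentagon by $s_j=\overline{[p_{j-1}p_{j+1}]}$. Adjacent labels are independent generic elements of $M$. With $e=p_1p_2$, the elements $p_0e\in A_{p_1}$ and $ep_3\in A_{p_2}$ have classes $s_1,s_2$ and product $p_0p_3$. Rotating the pentagon, we obtain Napier's rule:
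$$\bar s_j=s_{j+2}s_{j+3}.\tag{2}$$
If $s_1=x$ and $s_2=y$, then
$$s_4=\overline{xy},\qquad s_3=\bar x/\overline{xy},\qquad s_0=\bar y/\overline{xy},\qquad \bar s_0=y\bar x/\overline{xy}.\tag{3}$$

### 3.3. Addition

We use a generic form of the classical recovery of a field from its multiplication and the map $x\mapsto1-x$.

**Lemma 3.4.** *There are a definable algebraically closed field $K$ and a definable surjective homomorphism $\chi:M\to K^*$ with $\chi(x)+\chi(\bar x)=1$ for generic $x$. Also $t(x):=\bar x/x$ is generic whenever $x$ is.*

*Proof.* For independent generic $a,b\in M$ put $a\ominus b=a\cdot\overline{b/a}$. This is generic over $a$, and $a\ominus(a\ominus b)=b$. Substituting $b=axy$ and $c=ay$ and using (3), we get
$$(a\ominus b)\ominus(a\ominus c)=c\ominus b\tag{4}$$
for independent generic $a,b,c$.

By (4), the map $c\mapsto c\ominus b$ is a composite of two permutations of the elements generic over $a,b$. Hence any two of $a,b,a\ominus b$ are independent and define the third. In particular $t(b/a)=(a\ominus b)/b$ is generic.

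Define $u+v=a$ by $a\ominus u=v$, or equivalently by $a\ominus v=u$. This operation is commutative. Taking $c=b+u$ and $a=c+v$ in (4) gives $a=b+(u+v)$, so it is associative. By (F3) we obtain a connected abelian group $R$.

Since $m(a\ominus b)=ma\ominus mb$, multiplication extends to a definable action of $M$ on $R$ by automorphisms. This action has a generic orbit. Apply Zilber's field theorem to an infinite $M$-minimal quotient of $R$. We get a field $K$, a surjection $\rho:R\to K^+$ and a homomorphism $\chi:M\to K^*$ with $\rho(mx)=\chi(m)\rho(x)$.

As $mx=xm$ generically, $\rho/\chi$ is a nonzero constant on generic elements. So $\chi$ is onto and generically additive. Apply it to $a=b+(a\ominus b)$ and divide by $\chi(a)$. ∎

For regular $g$ write $c(g)=\chi([g])$ and $t(g)=t([g])$. Fix a frame over the base with $e_2=i$, and put $A_j=A_{e_j}$. A generic $g\in G$ has decompositions
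$$g=axb=uy^{-1},\tag{5}$$
with $(a,x,b)$ generic in $A_1\times A_2\times A_1$ and $(u,y)$ generic in $I\times A_2$.

To see this, it suffices to check that each such product has rank $3\ell$. If $g=axb$, then $e_1e_1^g=(x^2)^b$ has axis $e_2^b$, so $b,x,a$ are algebraic over $g$. If $g=uy^{-1}$, then $ge_2g^{-1}e_2=(ue_2)^2$ is regular, so $u,y$ are algebraic over $g$.

**Lemma 3.5.** *Squaring on $M$ has finite kernel.*

*Proof.* In (5), $r=ue_2$ is regular with axis orthogonal to $e_2$. Applying (1) to the two decompositions gives
$$[g]=[ab][x]=[r]\,\overline{[y]},\qquad [ge_2]=[ab^{-1}]\,\overline{[x]}=[r][y].$$
Hence $[ab]/[ab^{-1}]=t(x)t(y)$.

We claim that $a$ is the only element of $A_1$ with $axby\in I$. Suppose $hu\in I$ with $h\in A_1$. Then $u$ inverts $h$, so $h$ centralises $e_1$, $e_1^u$ and the axis of $(e_1u)^2$. That axis inverts $A_1$, so $h\in\{1,e_1\}$. Since $e_1u\notin I$, we have $h=1$.

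It follows that $(x,b,y)$ is generic. So the generic element $xby=u^a a^{-1}$ is an instance of (5) with the indices interchanged, and $[xy]/[xy^{-1}]=t(a)t(b)$.

Thus $\mu=[ab]/[ab^{-1}]$ and $\nu=t(a)t(b)$ are definable both over $(a,b)$ and over $(x,y)$. Since $\operatorname{rk}(a,b/x,y)=\ell$, we get $\operatorname{rk}(\mu,\nu)\le\ell$. As $\nu$ is generic, $\mu$ is algebraic over $\nu$. Replacing $a$ by $ae_1$ shows that $\mu'=\overline{[ab]}\big/\overline{[ab^{-1}]}$ is algebraic over $\nu'=t(b)/t(a)$.

The pair $(ab,ab^{-1})$ is generic. By (3), $\mu$ and $1/\mu'$ are the adjacent labels $s_1,s_0$ of a generic pentagon with $s_2=[ab^{-1}]$. So $(\mu,\mu')$ is generic in $M^2$, and hence so is $(\nu,\nu')$. Therefore the square $\nu\nu'=t(b)^2$ is generic, which proves the lemma. ∎

**Lemma 3.6.** *The field $K$ has characteristic $\ne2$. There are $\kappa\in K^*$ and a definable surjective homomorphism $\lambda:A\to K^*$ such that, for generic $a\in A$,*
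$$4c(a)=\kappa\lambda(a)+2+\kappa^{-1}\lambda(a)^{-1}.$$

*Proof.* Take a generic frame $(f_1,f_2,f_3)$ and an involution $r$ generic over it. Put $m_j=r\times f_j$, $x_j=[rf_j]$ and $y_j=x_j/\bar x_j$. For $j\ne k$, the pentagon $(r,m_j,f_j,f_k,m_k)$ is generic. So (2) gives
$$\overline{[m_jf_k]}=x_k/\bar x_j,\qquad [m_jm_k]=y_jy_k.\tag{6}$$

The labels $\bar x_1$ and $x_2/\bar x_1$ are adjacent. So $(x_1,x_2)$ is generic, and so is $(y_1,y_2)$. By Lemma 3.5, each $y_j$ is algebraic over the three products $y_jy_k$. Hence $(m_1m_3,m_3m_2)$ is conjugate to a generic pair $(a,b)\in A^2$.

Since $[m_1f_2]=\overline{[m_1f_3]}$, Lemma 3.4 and (6) give $\sum_j\chi(x_j)=1$. In terms of $Y_j=\chi(y_j)$ this reads
$$Y_1Y_2+Y_2Y_3+Y_3Y_1+2Y_1Y_2Y_3=1.$$
Therefore, for generic $(a,b)$,
$$\bigl(1-c(a)-c(b)-c(ab)\bigr)^2=4\,c(a)c(b)c(ab).\tag{7}$$

In characteristic 2, (7) makes $c+1$ a nonconstant generic homomorphism $A\to K^+$. This is impossible because $A$ is 2-divisible.

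So we may write $4c(a)=z_a+2+z_a^{-1}$, and similarly for $b$. The two roots of (7), as an equation in $c(ab)$, correspond in the same way to $z_az_b$ and $z_a/z_b$. Inverting $z_b$ if necessary, assume the first occurs. Then $(a,z_a)$, $(b,z_b)$ and their product are pairwise independent in $A\times K^*$.

By (F4), $(a,z_a)$ is generic in a coset of a connected subgroup $\Gamma$, which projects onto both factors. If $(1,\zeta)\in\Gamma$, take $(a,z_a)$ generic over $\zeta$. Then $(a,\zeta z_a)$ has the same type, so $\zeta z_a=z_a^{\pm1}$, which forces $\zeta=1$. Hence $\Gamma$ is the graph of the required $\lambda$. ∎

### 3.4. Linearisation

Let $\mathcal F$ be the $K$-space of definable functions $G\to K$ modulo generic equality. The group $G$ acts on it by right translation. Regard $c$ as an element of $\mathcal F$, and let $E$ be the span of its translates.

By (5), a generic $g$ equals $rb$, where $r$ is regular with axis orthogonal to $i$ and $b\in A$ is generic over $r$. For any $a\in A$, and $g$ generic over $a$, we have $c(ga)=c(r)c(ba)$. By Lemma 3.6, $c$ lies in the sum of the $A$-eigenspaces of $\mathcal F$ for the characters $\lambda,1,\lambda^{-1}$.

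Left translations preserve these eigenspaces. As $c$ is a class function, its right translates are also left translates. So $E$ lies in the same sum. Consequently, under any conjugate of $A$, any vector of $E$ generates a subspace of dimension at most 3.

By (5), $G=(A_1A_2A_1)^2$. Hence $\dim E\le3^6$. The representation on $E$ is definable, since generic equality is definable. It is nontrivial, since $c$ is nonconstant.

The image of $A$ is a one-dimensional algebraic torus. The image of $G$ is generated by conjugates of this torus, so it is a connected algebraic group. It has dimension at most 3 by (5), and it is perfect because $A=[A,w]$. It therefore maps onto $\mathrm{PGL}_2(K)$.

Let $N$ be the kernel of $G\to\mathrm{PGL}_2(K)$. If $N$ contained an involution, it would contain $I$, hence $A$, hence $G$. This proves Theorem A. ∎

## 4. Proof of Theorem B

We take the fields and the isomorphisms with $\mathrm{SL}_2$ to be definable, as we may.

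### 4.1. The torus

Let $T$ be a maximal torus of $LS$, let $T_2$ be its Sylow 2-subgroup, and let $V=\{1,i_1,i_2,i_3\}$ be its four-subgroup, with $i_1=i$. Then $C^\circ(V)=T\times O$. So $N(V)=N(T_2)$, and $C(T_2)=T\times O$ by (F5). Thus $W=N(V)/(T\times O)$ is a finite subgroup of $\mathrm{GL}_2(\mathbb Z_2)$.

All four-subgroups of $LS$ containing $i$ are conjugate in $LS$. As $G$ has one class of involutions, $W$ is transitive on $V\setminus\{1\}$. Choose $\sigma\in W$ of order 3 with $\sigma i_j=i_{j+1}$.

The kernel of $W$ on $V$ is a finite subgroup of the level 2 congruence subgroup, so it is an elementary abelian 2-group. It cannot have order 4, since $\sigma$ would then preserve its two eigenlines over $\mathbb Q_2$. So $|W|\le12$. Since $W$ contains the Weyl group of $LS$, it is dihedral of order 12. A Frattini argument now shows that $C(i)$ is connected.

The involutions inverting $T_2$ form a coset $Tw\subset LS$, and they invert $T$. Hence $N(V)$ normalises $T\langle w\rangle$, $T$ and $O$.

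For each involution $p$, let $K_p=L_pS_p$ be the corresponding conjugate of $LS$. It contains all involutions of $C(p)$. Eigenvalues of elements of $L_p$ and $S_p$ are well defined by conjugation into $L$ and $S$. We abbreviate $K_{i_j}$ to $K_j$, and similarly for $L_j$ and $S_j$.

An *edge* is an ordered pair of distinct commuting involutions. The group $G$ is transitive on edges. For an edge $(p,q)$, the group $K_p\cap C(q)=K_p\cap K_q$ is conjugate to $T\langle w\rangle$. We call its connected component $T_{pq}$.

Let $h_1:k^*\to T\cap L$ and $h':k'^*\to T\cap S$ be the standard parametrisations, and put $h_{j+1}=\sigma h_j$. The Weyl reflection of $S$ fixes $T\cap L$, inverts $T\cap S$, and interchanges $h_2$ and $h_3$. So there are definable homomorphisms $\phi,\psi$ with
$$h_2(t)h_3(t)=h_1(\phi t),\qquad h_2(t)h_3(t)^{-1}=h'(\psi t).\tag{8}$$
Both send $-1$ to $-1$, so both are injective on roots of unity of 2-power order.

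**Proposition 4.1.** *After possibly interchanging $L$ and $S$ and inverting $h'$, we have $\phi(t)=t^{-1}$, and $\psi$ extends to a field isomorphism $k\to k'$.*

*Proof when $\sigma$ fixes a nontrivial element $z$ of $T\cap L$ or $T\cap S$.* We may assume $z\in S$. Then $z$ centralises every $L_j$. It is not an involution, so it does not commute with $w$. Thus the definable connected group $D=\langle C_{L_1}(w),C_{L_2}(w)\rangle\le K_w$ does not contain $w$.

Conjugating $(w,i_j)$ to $(i_1,i_2)$ carries $C_{L_j}(w)$ to the group of elements $h_2(t^2)=h_1(\phi t)h'(\psi t)$. So the image of $D$ in either factor of $K_w/\langle w\rangle$ is connected and contains the image of $V$, a four-group. Such a subgroup lies in no Borel subgroup, so it is Zariski dense. By (F6) both projections of $D$ are onto.

Their kernels are normal subgroups of $S_w$ and $L_w$ not containing $w$, so they are trivial. Thus $D$ defines an isomorphism $\mathrm{PSL}_2(k)\to\mathrm{PSL}_2(k')$. Up to conjugation, this is induced by a field isomorphism $\theta$. Comparing eigenvalues gives $\psi=(\theta\phi)^{\pm1}$. Injectivity of the projections shows that $\psi$ has finite kernel.

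Finally, $h_1(t\phi(t))=h_1(t)h_2(t)h_3(t)$ is fixed by $\sigma$, so $\psi(t\phi(t))=1$. The connected group $\{t\phi(t):t\in k^*\}$ is therefore trivial. ∎

### 4.2. Proposition 4.1 in the remaining case

Assume now that $\sigma$ fixes no nontrivial element of $T\cap L$ or $T\cap S$.

The endomorphism $1+\sigma+\sigma^2$ maps each of these groups into its $\sigma$-fixed points. So it vanishes, and $\phi(t)=t^{-1}$. The endomorphism $\sigma-\sigma^2$ maps each group injectively into the other, and its square is $-3$. Hence both fields have characteristic 3, and $\psi$ is a group isomorphism.

An element of $T\cap S_1$ lying in $S_2$ or $L_2$ is fixed by two noncommuting reflections of $W$, and hence by $\sigma$. So for every edge $(p,q)$,
$$(T_{pq}\cap S_p)\cap S_q=(T_{pq}\cap S_p)\cap L_q=1.\tag{9}$$
By rank, $T_{pq}=(T_{pq}\cap S_p)\times(T_{pq}\cap S_q)$, and $T_{pq}\cap S_p$ projects isomorphically onto a maximal torus of each factor of $K_q/\langle q\rangle$.

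**Step 1: angles and apexes.** View $\mathrm{PSL}_2$ as $\mathrm{SO}_3$, acting on trace-zero matrices with the quadratic form $\det$. The involutions of $K_q$ other than $q$ are the pairs $(a,b)$ of unit vectors, up to simultaneous sign. Two of them, $(a,b)$ and $(c,d)$, commute exactly when they agree modulo $\langle q\rangle$, or $a\perp c$ and $b\perp d$.

An *apex* of a path of edges is an involution that inverts $T_{pq}$ for every edge $(p,q)$ of the path. Equivalently, it commutes with all vertices and lies in none of the groups $\langle p,q\rangle$. The apexes of a single edge form a coset of $T_{pq}$.

A path $(p,q,r)$ is a *long angle* if $pr\in L_q$ and $\operatorname{tr}(pr)\ne\pm2$. Its *value* is $(2-\operatorname{tr}(pr))/4$. In this case $p=(a,b)$ and $r=(c,b)$ in $K_q$, where $a,c$ span a nondegenerate plane. The apexes are the pairs $(n,d)$ with $n\perp a,c$ and $d\perp b$. They form one coset of
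$$R_q:=T_{pq}\cap S_q=T_{qr}\cap S_q.$$
By (9), a path of three edges with two long angles has exactly one apex.

Put $J(z)=(2-z-z^{-1})/4$, and define a bijection $\Psi:k\to k'$ by
$$\Psi(J(z))=J(\psi z).$$

Consider a pentagon $(v_j)$ with apex $u$, and write $v_j=(a_j,b_j)$ in $K_u$. Put
$$s_j=1-\langle a_{j-1},a_{j+1}\rangle^2,\qquad s'_j=1-\langle b_{j-1},b_{j+1}\rangle^2.$$
Expanding in an orthonormal basis containing $a_{j+2},a_{j+3}$, and similarly for the $b_j$, gives
$$1-s_j=s_{j+2}s_{j+3},\qquad 1-s'_j=s'_{j+2}s'_{j+3}.\tag{10}$$

By (8), $h_2(t^2)$ and $h_3(t^2)$ are the elements $h_1(t^{-1})h'(\psi t)^{\pm1}$. This has two consequences.

* **(a)** If $v_{j-1}v_{j+1}$ lies in $L_{v_j}$, with eigenvalues $z^{\pm1}$, then $s_j=J(z)$ and $s'_j=\Psi(s_j)$.
* **(b)** If $a_{j-1}a_{j+1}$ and $b_{j-1}b_{j+1}$ have eigenvalues $t^{\pm1}$ and $\psi(t)^{\pm1}$, then $v_{j-1}v_{j+1}$ lies in $L_{v_j}$ or in $L_{uv_j}$, with eigenvalues $t^{\pm2}$.

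**Step 2: a pentagon with five long angles.** Let $\zeta\in k^*$ have order 5. Put $\tau=\zeta+\zeta^{-1}$ and $\tau'=\psi(\zeta)+\psi(\zeta)^{-1}$. Both satisfy $X^2=1-X$, and $\tau$ generates $\mathbb F_9^*$.

Consider the circulant Gram matrix
$$\langle a_j,a_j\rangle=1,\qquad\langle a_j,a_{j+1}\rangle=0,\qquad\langle a_{j-1},a_{j+1}\rangle=\tau .$$
Its eigenvalues are $1+2\tau$, $1+\tau^2$ twice, and $0$ twice. So it has rank 3 and is realised by five unit vectors, which a rotation permutes cyclically. Since the characteristic is 3,
$$\operatorname{tr}(a_{j-1}a_{j+1})=-2\tau=\zeta+\zeta^{-1}.$$

Choose $b_j$ in the same way using $\tau'$. Fix an involution $u$ and put $v_j=(a_j,b_j)\in K_u$. Then (b) applies, and by cyclic symmetry the same alternative holds for all $j$. Replace every $v_j$ by $uv_j$ if necessary. We obtain a pentagon $v_1,\dots,v_5$ with apex $u$, all of whose angles are long of value $1-\tau^2=\tau$. Also $\Psi(\tau)=\tau'$. We take this pentagon to be defined over the base.

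**Step 3: bending.** Let $t\in R_{v_5}$ be generic. It centralises $v_4,v_5,v_1$. In $K_{v_1}$ write $v_5=(e,b)$ and $v_2=(a,b)$. Then
$$\gamma:=\langle e,a\rangle=(\zeta^2+\zeta^{-2})/2\ne0,\pm1 .$$
By (9), the first component of $t$ acts as a rotation about $e$ with generic eigenvalue $\alpha$. We have $v_2^t=(a^t,b)$ and
$$\langle a,a^t\rangle=\gamma^2+(1-\gamma^2)(\alpha+\alpha^{-1})/2 .$$
So $(v_2,v_1,v_2^t)$ is a long angle, whose value $x$ is generic in $k$.

The vertices $v_1,v_4$ are conjugate under $L_{v_5}$, which centralises $t$. So the same computation holds at $v_4$, with the same $\alpha^{\pm1}$. Thus the two paths
$$(v_3,v_2,v_1,v_2^t),\qquad(v_3,v_4,v_3^t,v_2^t)\tag{11}$$
have long angles, of values $(\tau,x)$ and $(x,\tau)$ respectively. Let $u_1,u_2$ be their apexes, and let $\mu:K_{v_3}\to\mathrm{PSL}_2(k')$ be the second projection.

*Claim: $\mu(u_1u_2)^2\ne1$.*

In $K_{v_1}$, the first component of $u$ is normal to $a,e$, and that of $u_1$ is normal to $a,a^t$. Their product is a rotation about $a$. To compute it, take $e=(0,0,1)$ and $a=(\delta,0,\gamma)$, and project $a^t$ to $a^\perp$. The eigenvalues of the rotation are $1,\beta^{\pm1}$, where
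$$\beta=\frac{\gamma(\alpha-1)+(\alpha+1)}{\gamma(\alpha-1)-(\alpha+1)}.\tag{12}$$
Likewise, in $K_{v_4}$, the first components of $uu_2$ and $u^tu_2$ are rotations with these eigenvalues.

By Step 1, $uu_1=r$ with $r\in R_{v_2}$, and $u^tu_2=r_1^t$ with $r_1\in R_{v_3}$. By (9), $r$ and $r_1$ are images of $\beta$ under homomorphisms definable over the base.

Put $r_2=uu_2=t^2r_1^t\in T_{v_3v_4}$. In $K_{v_4}$, its first projection has eigenvalue $\beta^{\pm1}$, and its second projection is that of $t^2r_1$. Squaring on $T_{v_3v_4}$ factors through these two projections. Hence $r_2^2=\chi_1(\alpha)\chi_2(\beta)$ for homomorphisms $\chi_1,\chi_2$ definable over the base, with $\chi_1$ onto $R_{v_4}$.

Now $u_1u_2=r^{-1}r_2$, and $\mu(r),\mu(r_2)$ lie in a common torus. Therefore
$$\mu(u_1u_2)^2=\mu\chi_1(\alpha)\,\chi_3(\beta)$$
for another such homomorphism $\chi_3$. By (9), $\mu\chi_1$ is nontrivial.

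If the claim failed, $(\alpha,\beta)$ would lie in a proper subgroup of $(k^*)^2$ definable over the base. But $\gamma\ne0,\pm1$, so the curve (12) is not a coset of a subtorus. Multiplication of two points of this curve is therefore dominant and generically finite. So the product of two independent copies of $(\alpha,\beta)$ has rank $2\operatorname{rk}k$, a contradiction. This proves the claim.

**Step 4: closing both paths.** In $K_{u_1}$, the first components of $v_3$ and $v_2^t$ have squared inner product $\tau x$, by the computation giving (10). This is generic. By (F2) and torsion lifting, $d(v_3v_2^t)$ contains an involution $q$. It commutes with $v_3,v_2^t,u_1,u_2$. It centralises $v_3v_2^t$, so it differs from $v_3$, $v_2^t$ and their products with $u_1$ or $u_2$, all of which invert that element.

In $K_{v_3}$, the vertices $v_2,v_4$ have a common second component $b_0$. The second components of $u_1,u_2$ are orthogonal to $b_0$. By the claim they are neither proportional nor orthogonal to each other. So the second component of $q$ is $\pm b_0$. That is,
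$$qv_2,\ qv_4\in L_{v_3}.$$

In particular $q\ne u_1,u_2$. Adjoining $q$ therefore closes the paths (11) to pentagons with apexes $u_1,u_2$. In both, (a) applies at $v_3$. Computing $s$ and $s'$ at $v_3$ by (10) gives
$$\Psi\!\left(\frac{1-x}{1-\tau x}\right)=\frac{1-\Psi x}{1-\tau'\Psi x},\qquad
\Psi\!\left(\frac{1-\tau}{1-\tau x}\right)=\frac{1-\tau'}{1-\tau'\Psi x}.\tag{13}$$

**Step 5: additivity.** Let $\theta:\mathbb F_9\to k'$ be the embedding with $\theta(\tau)=\tau'$. Let $\mathcal R$ be the set of nonconstant $f\in\mathbb F_9(X)$ such that $\Psi(f(x))=f^\theta(\Psi x)$ for generic $x$. It is closed under composition, so its Möbius elements form a subgroup of $\mathrm{PGL}_2(9)$.

Since $J(-z)=1-J(z)$ and $J(z^2)=4J(z)(1-J(z))$, the set $\mathcal R$ contains $1-X$ and $4X(1-X)$. It also contains the two functions $f_1,f_2$ of (13), and $f_2=1-\tau f_1$. Hence it contains $\tau X$, then all affine maps over $\mathbb F_9$, and then all of $\mathrm{PGL}_2(9)$.

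Both $4X(1-X)$ and $J$ are obtained from $X^2$ by composing with such Möbius maps. So $J\in\mathcal R$. For generic $z$ this gives $J(\psi z)=J(\Psi z)$, so $\Psi z=\psi(z)^{\pm1}$.

Inverting $h'$ if necessary, we have $\Psi=\psi$ generically. Then $\psi(z+1)=\psi(z)+1$ for generic $z$. Being multiplicative, $\psi$ is generically additive, so it agrees generically with an additive map $\psi_0$. For $a\in k^*$, the identity $\psi_0(az)=\psi(a)\psi_0(z)$ holds for generic $z$, hence for all $z$. Thus $\psi_0(a)=\psi(a)\psi_0(1)$, and $\psi_0(1)=1$ by generic agreement. This proves Proposition 4.1. ∎

### 4.3. A presentation of G₂

In this subsection only, the notation $T,V,w,K_p,L_p,S_p$ refers to $G_2(k)$ itself, with $L_p$ the long root factor. Here "generic" has its algebro-geometric meaning, over the algebraic closure of the prime field. By saturation, $k$ has infinite transcendence degree.

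**Proposition 4.2.** *Let $\tilde G$ be the free product of $K_1,K_2,K_3,K_w$ with their pairwise intersections identified. The natural map $\pi:\tilde G\to G_2(k)$ is an isomorphism.*

*Proof.* We use the standard action on the octonions [SV]. The $(-1)$-eigenspace of $w$ has an orthonormal basis $e_0,\dots,e_3$ of $V$-eigenvectors, where $T$ fixes $e_0$ and $i_j$ fixes $e_j$. The group $K_w$ acts on this space as $\mathrm{SO}_4$. The stabiliser of $e_0$ in $G_2(k)$ is $H=\langle L_1,L_2\rangle\cong\mathrm{SL}_3$. Put
$$D=H\cap K_w=\mathrm{SO}(e_1,e_2,e_3),\qquad Y_j=L_j\cap K_w,\qquad B_j=S_j\cap K_w.$$
Then $Y_j$ is the group of rotations in $D$ about $e_j$. The group $Y_jB_j$ is the maximal torus of $K_w$ preserving the plane $\langle e_0,e_j\rangle$, and $B_j$ induces all rotations of this plane. A star will denote the set of generic elements of $Y_j$ or $B_j$.

Two rewriting rules are valid in $\tilde G$.

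* *Euler decomposition.* A generic element of $L_jT$ lies in $TyT$ with $y\in Y_j$ generic. The same holds for $S_jT$ and $B_j$.
* *Sliding.* Let $X$ be $L_j$ or $S_j$, and let $X'$ be $L_l$ or $S_l$, with $l\ne j$. Their roots are independent, so $T=C_T(X)C_T(X')$. Hence $xTx'\subseteq Txx'T$ for $x\in X$ and $x'\in X'$.

We also use the following criterion. Let $P,X\le\tilde G$ map isomorphically onto connected algebraic groups. Suppose $Z\subseteq\langle P,X\rangle$ satisfies $ZP=Z$ and:

1. $\pi$ is injective on $Z$;
2. $\pi(Z)$ contains the generic elements of $\pi\langle P,X\rangle$;
3. $zx\in Z$ whenever $z\in Z$, $x\in X$ and the pair $(\pi z,x)$ is generic.

Then $\pi$ is injective on $\langle P,X\rangle$. Indeed, write an element $g$ of the kernel as a word in elements of $P$ and generic elements of $X$. Choose $z\in Z$ with $\pi z$ generic over the letters. Then $zg\in Z$, so $zg=z$.

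*First application.* Take $P=L_1T=C_H(i_1)$, $X=L_2T$ and $Z=PY_2^*P$.

Suppose $pyp'=y'$ in $H$, with $p,p'\in P$ and $y,y'\in Y_2^*$. Since $i_1$ inverts $Y_2$, we get $py^2p^{-1}=y'^2$. So $p$ normalises $Y_2$ and centralises $i_2$. The relation therefore lies in $K_2$ and holds in $\tilde G$. This proves (1). It also shows that $P\times Y_2\times P\to H$ has one-dimensional generic fibres, which gives (2).

For (3), Euler decomposition and sliding give $zx\in Py_2y_1x'$, with $(y_2,y_1,x')$ generic in $Y_2\times Y_1\times X$. The coordinate $\langle e_1,y_2y_1e_2\rangle$ is transcendental. So $Y_1$ can rotate $y_2y_1e_2$ into the plane $\langle e_1,e_2\rangle$, and $y_2y_1\in Y_1y_3Y_2$ in $D$, with $y_3\in Y_3^*$.

Absorb the last factor into $x'$, decompose and slide again. This gives $zx\in Py_3y_2'T$ with $(y_3,y_2')$ generic. As $\langle e_1,y_3y_2'e_1\rangle$ is transcendental, $y_3y_2'\in Y_1Y_2^*Y_1$ in $D$. Thus $zx\in Z$.

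We may now regard $H$ as a subgroup of $\tilde G$. It contains the subgroup $D=\langle Y_1,Y_2\rangle$ of $K_w$.

*Second application.* Take $P=H$, $X=K_1$ and $Z=HB_1^*H$. Here $P$ and $X$ generate $\tilde G$, because $K_w=\langle D,B_1\rangle$ and $K_j=\langle T,Y_jB_j\rangle$.

Suppose $hbh'=b'$ in $G_2(k)$, with $h,h'\in H$ and $b,b'\in B_1^*$. Applying both sides to $e_0$ shows that $h$ preserves $ke_1$. So $h$ preserves the quaternion algebra generated by $e_0,e_1$, which is the fixed algebra of $i_1$. The relation therefore lies in $K_1$, and (1) holds. Condition (2) holds because $H$ is transitive on the trace-zero vectors orthogonal to $e_0$ of any given nonzero norm.

For (3), decompose the right-hand $H$-factor of $z$ as in the first application. Using $[L_1,B_1]=1$ and sliding, we get $zx\in Hb_1y_2x'$, with $(b_1,y_2,x')$ generic in $B_1\times Y_2\times K_1$.

The unit vector $(b_1y_2)^{-1}e_0$ lies in $\langle e_0,e_1,e_3\rangle$ and has transcendental $e_3$-coordinate. An element of $Y_1B_1$ rotates it into $\langle e_0,e_3\rangle$. Hence $b_1y_2\in Db_3Y_1B_1$ in $K_w$, with $b_3\in B_3^*$.

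Absorb the factor from $Y_1B_1$ into $x'$, decompose its $S_1$-part and slide. This gives $zx\in Hb_3b_1'H$ with $(b_3,b_1')$ generic. As $\langle e_0,b_3b_1'e_0\rangle$ is transcendental, $b_3b_1'\in DB_1^*D$ in $K_w$. Thus $zx\in Z$. ∎

### 4.4. Identification

We return to $G$, and mark the objects of $G_2(k)$ by a superscript 0.

The coroots of $G_2(k)$ satisfy (8) with $\phi(t)=t^{-1}$ and $\psi(t)=t$. By Proposition 4.1 there is therefore an isomorphism $f_1:K_1^0\to K_1$ that maps $T^0$ to $T$ and commutes there with $\sigma$. Take $w=f_1(w^0)$.

Since $T$ is transitive on $Tw$ by conjugation, $\sigma$ has representatives centralising $w^0$ and $w$ in the two groups. Conjugating $f_1$ by these representatives gives an isomorphism $K_2^0\to K_2$ that agrees with $f_1$ on $K_1^0\cap K_2^0=T^0\langle w^0\rangle$. Now $w^0$ is conjugate to $i_2^0$ in $K_1^0$. So there is also an isomorphism $f_w:K_w^0\to K_w$ that agrees with $f_1$ on $K_1^0\cap K_w^0$.

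Choose a representative $n^0\in K_w^0$ of $\sigma$ of order 3, and put $n=f_w(n^0)$. Then $n$ has order 3, centralises $w$, and acts on $V$ as $\sigma$ does. So $n$ represents $\sigma$. Define $f_2,f_3$ by successively conjugating $f_1$ by $n^0$ and $n$. The four maps $f_1,f_2,f_3,f_w$ agree on all pairwise intersections.

By Proposition 4.2 and the simplicity of $G_2(k)$, they extend to an isomorphism of $G_2(k)$ onto a subgroup $G_0$ of $G$. This isomorphism is definable, since the four subgroups generate in boundedly many steps. The group $O$ centralises $K_1,K_2,K_3$, and hence $G_0$. Put $G_1=G_0\times O$. Its involutions are conjugate in $G_1$, and it contains their centralisers in $G$.

Suppose that $G_1\ne G$. We use the usual strong embedding argument. For $g\notin G_1$, the group $G_1\cap G_1^g$ has no involutions, so $i^g\notin G_1$. Nor does $d(ii^g)$ contain an involution, since it would lie in $G_1$ and commute with $i^g$. By (F1), the coset $C(i)g$ contains an involution.

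Fix an involution $u\notin G_1$. For each $h\in G_1$ there is $c\in C(i)$ such that $chu$ is an involution. Then $u$ inverts $ch$, so $ch\in G_1\cap G_1^u$. Let $X$ be the projection of $G_1\cap G_1^u$ to $G_0$. It is a definable subgroup without involutions, and it is transitive on the involutions of $G_0$. In particular $\operatorname{rk}X\ge8\operatorname{rk}k$.

The Zariski closure of $X$ has dimension greater than 6, so it contains a nontrivial torus and hence an involution. By transitivity it contains all involutions. So $X$ is Zariski dense.

In positive characteristic, density shows that $X^\circ$ has no nontrivial abelian normal subgroup. Its socle therefore contains an infinite simple definable subgroup. By (F6) this contains an involution, a contradiction.

In characteristic 0, $X$ meets a Borel subgroup in rank at least $2\operatorname{rk}k$. The image of this intersection in the maximal torus has no involutions, so it has smaller rank. Thus $X$ contains a nontrivial unipotent element. By (F6) it contains a closed one-parameter subgroup. The $X$-conjugates of this subgroup generate a closed subgroup, which is normal in $G_0$ by density. So $X=G_0$, again a contradiction.

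Hence $G=G_0\times O$. This proves Theorem B. ∎

## 5. The corollaries

*Proof of Corollary 1.* By [DW, Proposition 1], the Sylow 2-subgroup of $G$ is that of $\mathrm{PGL}_2(\mathbb C)$, we have $C=C^\circ(i)$ for an involution $i$, and $N_G(C)=C\rtimes\mathbb Z/2$ with the inversion action. So Theorem A applies with $A=C$.

Put $A_0=A\cap N$. We showed that $\operatorname{rk}G=3\ell$ and that $A/A_0$ is a one-dimensional torus. Hence $\operatorname{rk}N=3\operatorname{rk}A_0$ and $\operatorname{rk}A_0<\ell$. If $A_0\ne1$, the disjoint conjugates of $A_0\setminus\{1\}$ form a subset of $N$ of rank $2\ell+\operatorname{rk}A_0$, which is too large. So $A_0=1$. Then $N$ is finite, central and of odd order, so $N\le A$ and $N=1$. ∎

*Proof of Corollary 2.* We use the main theorem of [DJ]. In CiBo₂, the group $G$ is a connected nonsolvable $N_\circ^\circ$-group: the connected normaliser of every nontrivial definable connected abelian subgroup is solvable. Its Sylow 2-subgroup is that of $\mathrm{PSL}_2(\mathbb C)$. The group $A=C^\circ(i)$ is an abelian Borel subgroup, inverted by the other involutions of $C(i)$.

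By [De], $C(i)/A$ has exponent 2, and so it has order 2. Thus Theorem A applies. If $N^\circ$ is solvable, a Borel subgroup of $\mathrm{PGL}_2(K)$ lifts to a connected solvable group properly containing $A$, a contradiction. Otherwise the theorem of [DJ] applies to $N^\circ\trianglelefteq G$. Since $N^\circ$ has no involutions, it says that $G$ has 2-rank at most 1, also a contradiction.

In the remaining configurations CiBo₁ and CiBo₃, the Sylow 2-subgroups are 2-tori. ∎

*Proof of Corollary 3.* Prüfer 2-rank at least 3 is covered by [Bu]. By (F5), Prüfer 2-rank 1 forces 2-rank at most 2.

In Prüfer 2-rank 2 and 2-rank at least 3, Burdges and Cherlin [BC2, II and III] (see [Ch, §5]) prove the following alternative for a simple $K^*$-group $G$ of odd type. Either $G\cong\mathrm{PSp}_4(k)$, or $G$ has one class of involutions and the components of $C^\circ(i)$ form a central product $E=\mathrm{SL}_2(k)*\mathrm{SL}_2(k')$ with centre $\langle i\rangle$.

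In the second case $C^\circ(i)$ induces inner automorphisms on $E$, so $C^\circ(i)=EO$ with $O=C^\circ(E)$. The group $O$ has Prüfer 2-rank 0, so it has no involutions by [BBC]. Theorem B and simplicity give $G\cong G_2(k)$. ∎

## References

[AB] T. Altınel, J. Burdges, On analogies between algebraic groups and groups of finite Morley rank, *J. London Math. Soc.* 78 (2008).

[ABC] T. Altınel, A. Borovik, G. Cherlin, *Simple Groups of Finite Morley Rank*, AMS, 2008.

[ACD] T. Altınel, L. J. Corredor, A. Deloro, On quasi-Frobenius pairs of finite Morley rank, arXiv:2305.00830.

[BB] A. Borovik, J. Burdges, A new trichotomy theorem for groups of finite Morley rank, *J. London Math. Soc.* 77 (2008).

[BBC] A. Borovik, J. Burdges, G. Cherlin, Involutions in groups of finite Morley rank of degenerate type, *Selecta Math.* 13 (2007).

[BBN] A. Borovik, J. Burdges, A. Nesin, Uniqueness cases in odd type groups of finite Morley rank, *J. London Math. Soc.* 77 (2008).

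[BN] A. Borovik, A. Nesin, *Groups of Finite Morley Rank*, Oxford, 1994.

[Bu] J. Burdges, Signalizers and balance in groups of finite Morley rank, *J. Algebra* 321 (2009).

[BC1] J. Burdges, G. Cherlin, Semisimple torsion in groups of finite Morley rank, *J. Math. Logic* 9 (2009).

[BC2] J. Burdges, G. Cherlin, $L^*$-groups of odd type with restricted 2-toral actions, II: Component analysis; III: Identification of PSp₄; IV: Toward the identification of G₂, preprints, 2022.

[BCJ] J. Burdges, G. Cherlin, E. Jaligot, Minimal connected simple groups of finite Morley rank with strongly embedded subgroups, *J. Algebra* 314 (2007).

[Ch] G. Cherlin, Around the algebraicity problem in odd type, *Model Theory* 3 (2024).

[CJ] G. Cherlin, E. Jaligot, Tame minimal simple groups of finite Morley rank, *J. Algebra* 276 (2004).

[De] A. Deloro, Steinberg's torsion theorem in the context of groups of finite Morley rank, *J. Group Theory* 12 (2009).

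[DJ] A. Deloro, E. Jaligot, Involutive automorphisms of $N_\circ^\circ$-groups of finite Morley rank, *Pacific J. Math.* 285 (2016).

[DW] A. Deloro, J. Wiscons, The geometry of involutions in ranked groups with a TI-subgroup, *Bull. London Math. Soc.* 52 (2020).

[FW] P. Fong, W. J. Wong, A characterization of the finite simple groups $\mathrm{PSp}(4,q)$, $G_2(q)$, $D_4^2(q)$, I, *Nagoya Math. J.* 36 (1969).

[MP] Y. Mustafin, B. Poizat, Sous-groupes superstables de $\mathrm{SL}_2(K)$ et de $\mathrm{PSL}_2(K)$, *J. Algebra* 297 (2006).

[Po1] B. Poizat, *Stable Groups*, AMS, 2001.

[Po2] B. Poizat, Quelques modestes remarques à propos d'une conséquence inattendue d'un résultat surprenant de Monsieur Frank Olaf Wagner, *J. Symbolic Logic* 66 (2001).

[SV] T. A. Springer, F. D. Veldkamp, *Octonions, Jordan Algebras and Exceptional Groups*, Springer, 2000.

[Zi] M. Ziegler, A note on generic types, arXiv:math/0608433.
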